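\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[centering]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bs}{\backslash}
\newcommand{\eps}{\varepsilon}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Non-concentration in the cusps for Hecke eigenfunctions on semisimple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove two unconditional bounds for the mass of Hecke eigenfunctions in the cusps of congruence quotients of arbitrary rank. For every quasi-split semisimple group, no mass of cusp forms escapes into the deepest cusp, and the tail decays exponentially. For every semisimple group, the Hecke operators at one prime force the mass in the unit layer at logarithmic height $T$ to be $O(T^{-c})$. No bound towards the Ramanujan conjecture is assumed. Full non-escape of mass for general groups is not proved.
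\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

The arithmetic case of the quantum unique ergodicity conjecture of Rudnick and Sarnak \cite{RS94} predicts that the measures $|\phi|^2dx$ attached to Hecke--Maass forms equidistribute as the eigenvalue grows. On a non-compact quotient, the ergodic method of Lindenstrauss \cite{Lin06} identifies a limit only up to a scalar. One must show separately that no mass is lost in the cusps.

Soundararajan \cite{Sou10} did this for the modular surface, through an inequality for Hecke-multiplicative sequences. That inequality is also an input to the recent effective equidistribution theorem of Zenz \cite{Zen26}; see also \cite{Hua26}. Zaman \cite{Zam12} extended it to $\mathrm{SL}_2$ over number fields. De Faveri and Shem-Tov \cite{dFST24} treated a congruence quotient of hyperbolic $4$-space, and combined their result with \cite{STS24} to prove equidistribution of Pitale lifts \cite{dFST26}. For the problem on surfaces without Hecke operators, see \cite{CLT26}.

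The proofs in \cite{Sou10,Zam12,dFST24} start from explicit relations between Fourier coefficients. For a general group no such list of relations is available, and there are cusp forms which are far from tempered. In this paper we give two arguments which use no Fourier expansion and apply to groups of every type.

\subsection{Statement of results}

Let $G$ be a connected semisimple isotropic group over $\Q$, and give $X=G(\Q)\bs G(\A)$ its invariant probability measure. Fix an open compact subgroup $K_f\subset G(\A_f)$. In Section \ref{sec:hecke} we fix a set $\cP$ of primes of positive density at which $G$ is split and $K_f$ is hyperspecial. A \emph{Hecke eigenfunction} is a $K_f$-invariant element of $L^2(X)$ which is an eigenfunction of the spherical Hecke algebra $\mathcal{H}_p$ for every $p\in\cP$. Nothing is required at the real place, so Maass forms and holomorphic forms of all weights are included.

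Fix a minimal $\Q$-parabolic subgroup $P_0$. Let $\Delta$ be its set of simple roots, $\varpi_\alpha$ the fundamental weights, and $H:G(\A)\to\mathfrak{a}$ the logarithmic Iwasawa projection. The \emph{deepest cusp} $\mathcal{C}_T$ is the image in $X$ of
\[
\{g\in G(\A):\ \alpha(H(g))>T\ \text{ for all }\alpha\in\Delta\}.
\]

\begin{theorem}\label{thm:corner}
Suppose that $G$ is quasi-split. There are $c,C>0$, depending only on $G$ and $K_f$, such that every cuspidal Hecke eigenfunction $\phi$ of unit norm satisfies
\[
\int_{\mathcal{C}_T}|\phi(x)|^2\,dx\le Ce^{-cT}\qquad(T\ge1).
\]
\end{theorem}

Thus no mass escapes to the boundary strata attached to Borel subgroups. This applies, for instance, to all split exceptional groups over all number fields. In $\Q$-rank one the complement of $\mathcal{C}_T$ is compact, and we obtain the following.

\begin{corollary}
If $G$ is quasi-split of $\Q$-rank one, then every weak-$*$ limit of measures $|\phi_j|^2dx$, with $\phi_j$ cuspidal Hecke eigenfunctions of unit norm, is a probability measure.
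\end{corollary}

Our second result covers every group and all of the cusps. Let $\xi\in\mathfrak{a}$ satisfy $\alpha(\xi)=1$ for all $\alpha\in\Delta$, and put
\[
\hgt(g)=\max_{\alpha\in\Delta}\frac{\varpi_\alpha(H(g))}{\varpi_\alpha(\xi)}.
\]
Let $\fS$ be a Siegel domain covering $X$. The \emph{layer} $\mathcal{L}_T$ is the image in $X$ of $\{g\in\fS: T\le\hgt(g)\le T+1\}$. The layers with $T\ge1$ cover $X$ outside a compact set.

\begin{theorem}\label{thm:layer}
Let $G$ be arbitrary and fix one prime $p\in\cP$. There are $c>0$, depending only on the root datum, and $C>0$ such that every $K_f$-invariant $\mathcal{H}_p$-eigenfunction $\phi\in L^2(X)$ of unit norm satisfies
\[
\int_{\mathcal{L}_T}|\phi(x)|^2\,dx\le CT^{-c}\qquad(T\ge1).
\]
\end{theorem}

Cuspidality is not needed here. The theorem says that any mass which escapes to height $T$ must be spread over $\gg T^c$ layers.

These results fall short of non-escape of mass for general $G$. The bound in Theorem \ref{thm:layer} is not summable, and Theorem \ref{thm:corner} says nothing about the strata attached to larger parabolic subgroups.

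\subsection{Sketch of the argument}

\subsubsection{The deepest cusp}
We follow \cite{Sou10,dFST24} in looking at a height $T$ where the mass, suitably weighted, is largest, and in using many primes whose size depends on $T$. A Borel subgroup is amenable, so the deepest cusp carries only tempered spectrum. Hence $\phi$ must be nearly tempered at these primes.

Each prime then gives a bounded relation $R_p\phi=0$ with a large constant term. It expresses the fact that the operator $U_p$ is a root of a Hecke polynomial, which goes back to Andrianov; see \cite{Bul02,Hey21}. If $x$ denotes the height, then $x^k\phi$ can violate at most $k$ of these relations at once. As in the Efron--Stein decomposition \cite{ES81}, it therefore nearly satisfies most of them. This is impossible for a function concentrated near height $T$. The argument replaces the counting of prime factors in \cite{Sou10}.

\subsubsection{Layers}
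For a general parabolic subgroup, non-tempered eigenfunctions can live in the cusp, and some solutions of the $U_p$-recurrence decay as one descends. We show that the decaying solutions cannot account for all of the mass.

We lift $\phi$ to the chambers of the building at $p$, keeping only its dominant exponent. The norm of $\phi$ is recovered by pairing this lift with itself over opposite chambers. This is a finite version of Casselman's pairing \cite{Cas95} and of the Patterson--Sullivan distributions of \cite{AZ07}. Two opposite directions cannot both point strictly into a horoball. On chambers which do not point inward, the lift satisfies a recurrence without decaying solutions, so it is spread over many layers. The strategy is close in spirit to proofs of absence of eigenvalues on spaces of infinite volume, such as \cite{WW23}.

\subsubsection{What is missing}
The first argument tolerates only a small power of $p$ as a loss in the local estimate. The second gives a local estimate for all eigenvalues, but we do not control its dependence on $p$ to that precision.

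\section{Preliminaries}

\subsection{Reduction theory}\label{sec:reduction}

The map $H$ is defined using a maximal compact subgroup $\prod_vK_v$ of $G(\A)$ in good position. Shrinking $K_f$, we assume that it is contained in this subgroup. Put $\fS(t)=\{g:\alpha(H(g))>t\text{ for all }\alpha\in\Delta\}$, and let $P_\alpha\supset P_0$ be the maximal parabolic subgroup attached to $\alpha$. We use the following standard facts \cite{Bor69,God64}.
\begin{itemize}
\item[(R1)] There is $t_1$ such that $G(\A)=G(\Q)\fS$, where $\fS=\fS(t_1)$.
\item[(R2)] For each $t$ there is $C_t$ with the following property. If $g,\gamma g\in\fS(t)$ and $\gamma\in G(\Q)$, then $|H(g)-H(\gamma g)|\le C_t$. If moreover $\alpha(H(g))>C_t$, then $\gamma\in P_\alpha(\Q)$.
\end{itemize}
For a $\Q$-parabolic subgroup $P$, we give $P(\Q)\bs G(\A)$ the measure compatible with that of $X$, and we view functions on $X$ as functions on this space.

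\subsection{Hecke operators}\label{sec:hecke}

Choose a maximal $\Q$-torus $\mathbf{T}$ in the standard Levi subgroup of $P_0$. Let $\cP$ be the set of sufficiently large primes which split completely in the splitting field of $\mathbf{T}$. For $p\in\cP$ we may assume that $K_p=G(\Z_p)$ for a split model containing $\mathbf{T}$, and that $K_p$ is a factor of $K_f$. Choose a Borel subgroup $B=\mathbf{T}N$ over $\Q_p$ contained in $P_0$, with opposite $\bar B=\mathbf{T}\bar N$. We write $G_p=G(\Q_p)$, and similarly for other groups.

Let $\Lambda$ be the cocharacter lattice of $\mathbf{T}$, let $W$ be the Weyl group, and let $w_0$ be its longest element. Put $D=|W|$ and $\lambda^*=-w_0\lambda$. We denote absolute roots by $\beta$, and half the sum of the positive ones by $\rho$. Elements of $W$ are represented in $K_p$.

Let $I=\bar N(p\Z_p)B(\Z_p)$ be the Iwahori subgroup. On right $I$-invariant functions define
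\[
[g]f(y)=\int_I f(yig)\,di,\qquad\theta_\lambda=p^{\ip{\rho}{\lambda}}[\lambda(p)^{-1}]\quad(\lambda\text{ dominant}).
\]
Compact groups always carry probability measures. The adjoint of $[g]$ is $[g^{-1}]$.

We recall the theorems of Bernstein and Macdonald; see \cite{HKP10,Mac71}. The map $\lambda\mapsto\theta_\lambda$ extends to a homomorphism $f\mapsto f(\theta)$ from $\C[\Lambda]$ to the Iwahori--Hecke algebra. It takes $\C[\Lambda]^W$ onto the center, which acts on $K_p$-invariant vectors as $\mathcal{H}_p$ through the Satake isomorphism. If $v$ is $K_p$-invariant and $f$ is a linear combination of dominant elements of $\Lambda$, then
\begin{equation}\label{eq:macdonald}
\ip{f(\theta)v}{v}=\ip{\hat f(\theta)v}{v},\qquad
\hat f(\chi)=\frac{1}{W(p^{-1})}\sum_{w\in W}f(w\chi)\prod_{\beta>0}\frac{1-p^{-1}(w\chi)(\beta^\vee)^{-1}}{1-(w\chi)(\beta^\vee)^{-1}}.
\end{equation}
Here $\chi:\Lambda\to\C^\times$ is a character, $W(\cdot)$ is the Poincar\'e polynomial, and $\hat f\in\C[\Lambda]^W$. For $f=1$ one has $\hat f=1$.

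An eigenfunction $\phi\in L^2(X)$ of $\mathcal{H}_p$ has a \emph{parameter} $\chi$, with $f(\theta)\phi=f(\chi)\phi$ for $f\in\C[\Lambda]^W$. We write $|\chi(\lambda)|=p^{\ip{\nu}{\lambda}}$, and choose $\chi$ in its $W$-orbit so that $\nu$ is dominant. For fixed $p$, all parameters lie in a fixed compact set. Since $\mathcal{H}_p$ acts on $L^2(X)$ by a $*$-representation, the character
\begin{equation}\label{eq:dual}
\chi^*(\lambda)=\overline{\chi(\lambda^*)}
\end{equation}
lies in $W\chi$. Its real part $\nu^*=-w_0\nu$ is also dominant.

\section{The two main inequalities}

\subsection{Statement of results}

Suppose first that $G$ is quasi-split. On $P_0(\Q)\bs G(\A)$ put $h=\min_{\alpha}\alpha\circ H$. By (R2) there is $T_0\ge1$ such that $\{h>T_0\}$ injects into $X$. For $T\ge T_0$ let
\[
m(T)=\int_{h>T}|\phi|^2=\int_{\mathcal{C}_T}|\phi|^2.
\]

\begin{theorem}\label{thm:comparison}
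Let $G$ be quasi-split. There are $s,C>0$ such that every bounded Hecke eigenfunction satisfies
\[
m(T)\le Ce^{-sT+\sqrt T}\,m(T_0)\qquad(T\ge T_0).
\]
\end{theorem}

For the second inequality let $G$ be arbitrary. Fix $p\in\cP$, and fix generators $f_1,\dots,f_e$ of $\C[\Lambda]^W$.

\begin{proposition}\label{prop:quasimode}
Let $\alpha\in\Delta$, let $Y=P_\alpha(\Q)\bs G(\A)$, and put $h=\varpi_\alpha\circ H$. Let $\chi$ be the parameter of an $\mathcal{H}_p$-eigenfunction in $L^2(X)$. Suppose that $u\in L^2(Y)$ is $K_p$-invariant, that $\norm{u}\le1$, and that
\[
\norm{(f_i(\theta)-f_i(\chi))u}\le\eps\qquad(1\le i\le e).
\]
Then, for every $t\in\R$,
\[
\int_{|h-t|\le1}|u|^2\ll\eps^c.
\]
Here $c>0$ depends only on the root datum, and the implied constant depends only on $G$ and $p$.
\end{proposition}

\subsection{Deduction of Theorems \ref{thm:corner} and \ref{thm:layer}}

\begin{proof}[Proof of Theorem \ref{thm:corner}]
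Convolving a cuspidal $L^2$-function with an element of $C_c^\infty(G(\R))$ gives a bounded function \cite{MW95}, and preserves Hecke eigenvalues. So $\phi$ is an $L^2$-limit of bounded Hecke eigenfunctions. Apply Theorem \ref{thm:comparison} to these and pass to the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:layer}]
We may assume that $T$ is large. Let $g\in\fS$ have $\hgt(g)=t$, with the maximum attained at $\alpha$. Then $H(g)=t\xi-\sum_{\alpha'\ne\alpha}x_{\alpha'}\alpha'^\vee$ with $x_{\alpha'}\ge0$, so $\alpha(H(g))\ge t$.

Fix $\alpha$, and let $Y$ and $h$ be as in Proposition \ref{prop:quasimode}. Let $\Omega(r)\subset Y$ be the image of $\{g\in\fS:\alpha(H(g))>r\}$. By the previous paragraph, it suffices to bound the mass of $\phi$ on
\begin{equation}\label{eq:piece}
\Omega(3T/4)\cap\{|h-T\varpi_\alpha(\xi)|\le\varpi_\alpha(\xi)\}.
\end{equation}

Let $\mathcal{K}\subset G_p$ be a symmetric compact set containing the supports of the Hecke operators corresponding to the $f_i$. By (R1) and (R2) there are constants $r_0,C_1$ such that $\Omega(r_0)$ injects into $X$, and
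\[
\Omega(r)\mathcal{K}\subset\Omega(r-C_1)\qquad\text{for }r\ge r_1:=r_0+C_1.
\]
Put $\varrho(y)=\sup\{r:y\in\Omega(r)\}$ and
\[
\kappa=\min\bigl(1,\max(0,2(\varrho-r_1)/T)\bigr).
\]
The function $\kappa$ is $K_p$-invariant, is supported in $\Omega(r_1)$, and equals $1$ on $\Omega(3T/4)$. It satisfies $|\kappa(yg)-\kappa(y)|\le2C_1/T$ for $g\in\mathcal{K}$. Hence $u=\kappa\phi$ satisfies the hypotheses of Proposition \ref{prop:quasimode} with $\eps\ll1/T$. Covering \eqref{eq:piece} by boundedly many sets $\{|h-t|\le1\}$ gives the result.
\end{proof}

\section{Two elementary lemmas}

\begin{lemma}\label{lem:commuting}
Let $R_1,\dots,R_n$ be contractions of a Hilbert space such that $R_i$ commutes with $R_j$ and $R_j^*$ whenever $i\ne j$. Write $R_{\mathcal{I}}=\prod_{i\in\mathcal{I}}R_i$. Then for every vector $v$ and integer $k\ge0$,
\[
\sum_i\norm{R_iv}^2\le(k+1)\norm{v}^2+(k+1)!\sum_{|\mathcal{I}|=k+1}\norm{R_{\mathcal{I}}v}^2.
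\]
\end{lemma}

\begin{proof}
The operators $A_i=R_i^*R_i$ commute, satisfy $0\le A_i\le1$, and have $\prod_{i\in\mathcal{I}}A_i=R_{\mathcal{I}}^*R_{\mathcal{I}}$. By the spectral theorem it suffices to show, for numbers $a_i\in[0,1]$ with sum $\sigma$, that
\[
\sigma\le k+1+(k+1)!\sum_{|\mathcal{I}|=k+1}\prod_{i\in\mathcal{I}}a_i.
\]
If $\sigma\ge k+1$, choosing the indices one at a time shows that the last term is at least $\sigma(\sigma-1)\cdots(\sigma-k)\ge\sigma$.
\end{proof}

\begin{lemma}\label{lem:poly}
Let $Q$ be a monic polynomial of degree at most $d$, whose roots have modulus at least $e^{-C/n}$ for some integer $n\ge1$. Then $1=A+A'Q$ for polynomials $A,A'$ of degree at most $dn$ whose coefficients satisfy
\[
\norm{A}_{\ell^2}\ll_{C,d}n^{-1/2},\qquad\norm{A'}_{\ell^1}\ll_{C,d}n^d.
\]
\end{lemma}

\begin{proof}
For each root $\zeta$ let $k_\zeta(z)=\frac1n\sum_{i=1}^n(z/\zeta)^i$. Then $\norm{k_\zeta}_{\ell^1}\ll1$ and $\norm{k_\zeta}_{\ell^2}\ll n^{-1/2}$. The quotient $(1-k_\zeta(z))/(z-\zeta)$ is a polynomial of $\ell^1$-norm $O(n)$. Take $A=1-\prod_\zeta(1-k_\zeta)$, where the roots are counted with multiplicity.
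\end{proof}

\section{Proof of Theorem \ref{thm:comparison}}

In this section $G$ is quasi-split, $Y=P_0(\Q)\bs G(\A)$ and $h=\min_\alpha\alpha\circ H$. For $p\in\cP$ we have $B=P_0$. Let $a\in\Lambda$ be the sum of the positive coroots. It is defined over $\Q$, and $\ip{\alpha}{a}=2$ for all $\alpha\in\Delta$. Implied constants do not depend on $p$ or $\phi$.

\subsection{The local relations}

Let $\chi_p$ be the parameter of $\phi$ at $p$, and put
\[
p^{r_p}=\max_{w\in W}|\chi_p(wa)|,\qquad Q_p(z)=\prod_{w\in W}\bigl(z-\overline{\chi_p(wa)}\bigr).
\]
Since $\sum_wwa=0$, we have $|Q_p(0)|=1$.

\begin{lemma}\label{lem:nontempered}
There is $C_0\ge1$ such that, if $p^{r_p}\ge2$ and $T-C_0\log p\ge T_0$, then
\[
m(T)\le4^{D+1}p^{-2r_p}\,m(T-C_0\log p).
\]
\end{lemma}

\begin{proof}
Let $e_k\in\C[\Lambda]^W$ be the $k$-th elementary symmetric function of the $D$ elements $wa$. Every root of a monic polynomial has modulus at most $2\max_k|c_k|^{1/k}$, where $c_k$ is the $k$-th coefficient after the leading one. Hence $|e_k(\chi_p)|\ge p^{r_p}/2$ for some $k$.

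The representation of $G_p$ on $L^2(Y)$ is unitarily induced from the amenable group $B_p$, so it is tempered. Therefore $e_k(\theta)$ has norm at most $2^D$ on $K_p$-invariant vectors in $L^2(Y)$. The corresponding spherical function is supported on double cosets $K_p\lambda(p)K_p$ with $\lambda$ in a set independent of $p$. Translation by these changes $h$ by at most $C_0\log p$. Now apply $e_k(\theta)$ to $\phi\one_{h>T-C_0\log p}$, and restrict the result to $\{h>T\}$, where it equals $e_k(\chi_p)\phi$.
\end{proof}

A $K_p$-invariant function on $Y$ is determined by its restriction to the points $y_0$ whose component at $p$ lies in $B_p$. Define an operator on such functions by
\[
U_pf(y_0)=p^{\ip{\rho}{a}}\int_{N(\Z_p)}f(y_0n\,a(p))\,dn.
\]

\begin{lemma}\label{lem:Up}
The operator $U_p$ is a contraction on $K_f$-invariant vectors in $L^2(Y)$. It commutes with $U_q$ and $U_q^*$ for $q\ne p$. For every function $F$ on $\R$,
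\begin{equation}\label{eq:shift}
F(h)\,U_p=U_p\,F(h+2\log p).
\end{equation}
Finally, $Q_p(U_p)\phi=0$.
\end{lemma}

\begin{proof}
The points $y_0$ form the space $P_0(\Q)\bs(G(\A^p)\times B_p)$, and the measure on it comes from left Haar measure on $B_p$. So $p^{\ip{\rho}{a}}$ times right translation by $a(p)$ is unitary, and $U_p$ is a contraction. Restricting at both $p$ and $q$, we see that $U_p$ and $U_q$ are right convolutions on the different factors $B_p$ and $B_q$. This gives the commutation. Equation \eqref{eq:shift} holds because $h(y_0n\,a(p))=h(y_0)-2\log p$.

We have $\prod_w(\theta_a-\theta_{wa})=0$, and the $e_k(\theta)$ are central. Taking adjoints gives $Q_p(\theta_a^*)\phi=0$. By the Iwahori factorization, $\theta_a^*$ is given at the points $y_0$ by the formula defining $U_p$.
\end{proof}

\subsection{An extremal height}

The volume of $\{h>T\}$ is $O(e^{-c_0T})$ for some $c_0>0$. Put
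\[
\eta=\frac1{8D},\qquad s=\min\Bigl(\frac{\eta}{C_0},\frac{c_0}{2}\Bigr).
\]
Since $\phi$ is bounded, the continuous function $m(t)e^{st-\sqrt t}$ on $[T_0,\infty)$ tends to $0$. We may assume that it is not identically zero. Let $T$ be a point where it attains its maximum, so that
\begin{equation}\label{eq:extremal}
m(t)\le m(T)\exp\bigl(-s(t-T)+\sqrt t-\sqrt T\bigr)\qquad(t\ge T_0).
\end{equation}
It suffices to show that $T$ is bounded independently of $\phi$. We assume that $T$ is large and derive a contradiction.

Let $\Pi=T^{8D+6}$ and $\mathcal{Q}=\cP\cap[\Pi,2\Pi]$, so that $|\mathcal{Q}|\gg\Pi/\log\Pi$. If some $p\in\mathcal{Q}$ had $r_p\ge\eta$, then Lemma \ref{lem:nontempered} and \eqref{eq:extremal} would give $1\le4^{D+1}p^{-2\eta+C_0s}\le4^{D+1}p^{-\eta}$, which is false. Hence $r_p<\eta$ for all $p\in\mathcal{Q}$.

Put $x=h-T$ and $\sigma=s-1/(2\sqrt T)\in(0,s)$, and define
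\[
u=m(T)^{-1/2}\,e^{\sigma x/2}\,\one_{h>T/2}\,\phi.
\]
Then $\norm{u}\ge1$. By \eqref{eq:extremal},
\begin{equation}\label{eq:gaussian}
\int_{t\le h\le t+1}|u|^2\ll\exp\Bigl(-\frac{(\sqrt t-\sqrt T)^2}{2\sqrt T}\Bigr)\qquad(t\ge T/2).
\end{equation}
In particular $\norm{x^ku}^2\ll T^{2D+1}$ for $0\le k\le D$.

\subsection{Most relations survive multiplication by the height}

For $p\in\mathcal{Q}$ let $Z_p$ be the sum of the absolute values of the coefficients of $Q_p(p^\sigma z)$, and put
\[
R_p=Z_p^{-1}Q_p(p^\sigma U_p).
\]
Then $\norm{R_p}\le1$ and $Z_p\ll p^{D(\eta+s)}\le p^{1/4}$. By Lemma \ref{lem:Up} we have $R_p(e^{\sigma x/2}\phi)=0$. Thus $R_pu$ is supported in the strip $T/2<h\le T/2+2D\log p$, and depends only on the restriction of $u$ to that strip. By \eqref{eq:gaussian},
\begin{equation}\label{eq:tiny}
\norm{R_pu}\ll e^{-c_1\sqrt T}
\end{equation}
for an absolute constant $c_1>0$.

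Write $\ad R=xR-Rx$. By \eqref{eq:shift} we have $\ad U_p^j=j\ell_pU_p^j$, where $\ell_p=2\log p$. So $\ad^iR_p$ is a polynomial in $U_p$ of norm $O(\ell_p^i)$.

Let $0\le k\le D$ and let $\mathcal{I}\subset\mathcal{Q}$ have $k+1$ elements. By the Leibniz rule, $R_{\mathcal{I}}x^ku$ is a bounded linear combination of terms
\[
x^{k-j}\prod_{p\in\mathcal{I}}\bigl(\ad^{i_p}R_p\bigr)\,u,\qquad\sum_{p\in\mathcal{I}}i_p=j\le k.
\]
In each term some $i_p$ is zero. The factors commute, so we may apply that factor first. The term is then supported where $|x|\le T$, and \eqref{eq:tiny} shows that its norm is $\ll T^{O(1)}e^{-c_1\sqrt T}$. There are $T^{O(1)}$ sets $\mathcal{I}$. Lemma \ref{lem:commuting} therefore gives
\[
\sum_{k=0}^D\sum_{p\in\mathcal{Q}}\norm{R_px^ku}^2\ll T^{2D+1}.
\]
Fix a prime $p\in\mathcal{Q}$ such that $\norm{R_px^ku}^2\ll T^{2D+1}/|\mathcal{Q}|$ for all $0\le k\le D$.

\subsection{Conclusion}

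The operator $\prod_{j=1}^D(\ad-j\ell_p)$ kills $U_p,\dots,U_p^D$. Hence
\[
\prod_{j=1}^D(\ad-j\ell_p)\,R_p=(-\ell_p)^D\,D!\,Z_p^{-1}Q_p(0)\cdot\mathrm{Id}.
\]
The left side is a linear combination of the operators $x^iR_px^k$ with $i+k\le D$, with coefficients $O(\ell_p^D)$. Applying both sides to $u$ and pairing with $u$, we obtain
\[
Z_p^{-1}\ll\max_{i,k}\norm{R_px^ku}\,\norm{x^iu}\ll T^{2D+1}|\mathcal{Q}|^{-1/2}.
\]
It follows that $|\mathcal{Q}|\ll\Pi^{1/2}T^{4D+2}=\Pi/T$. For large $T$ this contradicts $|\mathcal{Q}|\gg\Pi/\log\Pi$, and Theorem \ref{thm:comparison} is proved. \qed

\section{Hecke operators on Bruhat cells}

From now on $G$ is arbitrary and $p\in\cP$ is fixed. Implied constants may depend on $p$. We write $P=P_\alpha=MN_P$, and take $Y$ and $h$ as in Proposition \ref{prop:quasimode}. Let $a\in\Lambda$ now denote a dominant cocharacter, defined over $\Q$, whose centralizer is $M$. Put $\ell=\varpi_\alpha(a)\log p>0$.

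We have $G_p=\bigsqcup_{w\in W_M\bs W}P_pwI$. Since $P(\Q)\subset P_p$, this partitions $Y$ into \emph{cells} $Y_w$, according to the component at $p$. Let $\one_w$ denote multiplication by the indicator function of $Y_w$, and order $W_M\bs W$ by the Bruhat order. We put
\[
\theta_\lambda^w=\one_w\theta_\lambda\one_w,\qquad J=[w_0].
\]
The operator $J$ is self-adjoint and fixes $K_p$-invariant vectors. Functions of $h$ commute with $J$ and with each $\one_w$.

\begin{lemma}\label{lem:cells}
Let $w,w'\in W_M\bs W$, and let $\lambda$ be dominant.
\begin{enumerate}
\item[(a)] We have $\one_w\theta_\lambda\one_{w'}=0$ unless $w'\ge w$.
\item[(b)] Put $b=w^{-1}a$. There is a contraction $S$ of the $I$-invariant vectors in $L^2(Y_w)$ such that $F(h)S=SF(h+\ell)$ for every function $F$, and
\[
\theta^w_{\lambda-jb}=S^j\theta^w_\lambda\qquad\text{whenever $j\ge0$ and $\lambda-jb$ is dominant.}
\]
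\item[(c)] We have $\one_wJ\one_{w'}=0$ unless $w'\ge ww_0$. Moreover $\theta_\lambda^*J=J\theta_{\lambda^*}$.
\end{enumerate}
\end{lemma}

\begin{proof}
An $I$-invariant function on $Y_w$ is determined by its values at the points $y_0w$, where the component of $y_0$ at $p$ lies in $P_p$. By the Iwahori factorization,
\begin{equation}\label{eq:theta}
\theta_\lambda f(y_0w)=p^{\ip{\rho}{\lambda}}\int_{\bar N(p\Z_p)}f\bigl(y_0w\,\bar n\,\lambda(p)^{-1}\bigr)\,d\bar n.
\end{equation}
The cell of a point is read off from the reduction modulo $p$ of its image in the flag variety $P\bs G$. The points in \eqref{eq:theta} have image in the opposite Schubert cell $P\bs Pw\bar B$, so their reductions lie in its closure. That closure meets $P\bs Pw'B$ only if $w'\ge w$, and it meets $P\bs PwB$ only at the point $w$. This proves (a).

For (b), write $w\bar nw^{-1}=n_1n_2$ with $n_1\in P_p$ and $n_2$ in the unipotent radical opposite to $N_P$. The point in \eqref{eq:theta} equals
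\[
y_0\,n_1\,(w\lambda)(p)^{-1}\,n_2'\,w,\qquad n_2'=(w\lambda)(p)\,n_2\,(w\lambda)(p)^{-1}.
\]
It lies in $Y_w$ exactly when it reduces to the point $w$, that is, when $n_2'\in w\bar N(p\Z_p)w^{-1}$. This has probability $p^{-d_w(\lambda)}$, where
\[
d_w(\lambda)=\sum_{\beta>0,\ \ip{\beta}{b}>0}\ip{\beta}{\lambda}.
\]
The left side of \eqref{eq:theta} is unchanged when $y_0$ is multiplied on the right by an element of $I_w=P_p\cap wIw^{-1}$, and $n_1\in I_w$. Therefore
\begin{equation}\label{eq:block}
\theta^w_\lambda f(y_0w)=p^{\ip{\rho}{\lambda}-d_w(\lambda)}\int_{I_w}f\bigl(y_0\,i\,(w\lambda)(p)^{-1}w\bigr)\,di.
\end{equation}
Define
\[
Sf(y_0w)=p^{\ip{\rho}{a}}\int_{I_w}f\bigl(y_0\,i\,a(p)\,w\bigr)\,di.
\]
The measure in the variable $y_0$ comes from left Haar measure on $P_p$. As in Lemma \ref{lem:Up}, it follows that $S$ is a contraction, and that $F(h)S=SF(h+\ell)$. We have $a(p)I_wa(p)^{-1}\subset I_w$ and
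\[
d_w(b)-\ip{\rho}{b}=\tfrac12\sum_{\beta>0}|\ip{\beta}{b}|=\ip{\rho}{a}.
\]
Applying $S^j$ to \eqref{eq:block} therefore gives the same formula with $\lambda-jb$ in place of $\lambda$. This proves (b).

For (c), the points $y_0wiw_0$ with $i\in I$ reduce into $P\bs PwBw_0=P\bs Pww_0\bar B$. This gives the first assertion. Since $w_0\bar N(p\Z_p)w_0^{-1}\subset I$, we have $J\theta_\lambda=p^{\ip{\rho}{\lambda}}[w_0\lambda(p)^{-1}]$. Its adjoint is
\[
p^{\ip{\rho}{\lambda}}[\lambda(p)w_0]=p^{\ip{\rho}{\lambda}}[w_0\lambda^*(p)^{-1}]=J\theta_{\lambda^*},
\]
which gives the second.
\end{proof}

For dominant $\nu$, call a cell $w$ \emph{inward for $\nu$} if $\ip{\nu}{w^{-1}a}>0$, and \emph{outward} otherwise. Since $\nu$ and $a$ are dominant, the function $w\mapsto\ip{\nu}{w^{-1}a}$ is non-increasing in the Bruhat order. So every cell above an outward cell is outward.

\begin{corollary}\label{cor:opposite}
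If $w'$ is inward for $\nu$ and $w$ is inward for $\nu^*$, then $\one_wJ\one_{w'}=0$.
\end{corollary}

\begin{proof}
We have $\ip{\nu}{(ww_0)^{-1}a}=-\ip{\nu^*}{w^{-1}a}<0$. Thus every cell $w'\ge ww_0$ is outward for $\nu$, and Lemma \ref{lem:cells}(c) applies.
\end{proof}

\section{Concluding the proof of Proposition \ref{prop:quasimode}}

We may assume that $\eps$ is small. For a function $f$ on $Y$, write $\norm{f}_R$ for its $L^2$-norm on $\{|h-t|\le R\}$. Every fixed element of the Iwahori--Hecke algebra is bounded on $L^2(Y)$ and changes heights by $O(1)$.

\subsection{Isolating the dominant exponent}

For each set $\Sigma$ of simple roots, fix a dominant $\mu_\Sigma\in\Lambda$ whose stabilizer is the parabolic subgroup $W_\Sigma$. Make the choices compatible with $\lambda\mapsto\lambda^*$.

Let $\mu=\mu_\Sigma$ and $b\in Wa$. Consider the following regular function of two characters $\chi',\chi$:
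\[
\prod_{v\in W_\Sigma}\bigl(\chi'(-b)-(v\chi)(-b)\bigr)\prod_{w\notin W_\Sigma}\bigl(\chi'(\mu)-(w\chi)(\mu)\bigr).
\]
It vanishes whenever $\chi'\in W\chi$. By the Nullstellensatz, its $n_0$-th power lies in the ideal generated by the functions $f_i(\chi')-f_i(\chi)$, for some integer $n_0$. We take $n_0$ larger than the number of positive roots, and valid for all $\Sigma$ and $b$. Put $d=n_0D$.

Let $K$ be a large constant depending only on the root datum, to be specified below. Consider the intervals $(\eps^{K^{1-j}},\eps^{K^{-j}})$ for $1\le j\le\operatorname{rank}G+1$. They are disjoint, so one of them contains none of the numbers $\ip{\nu}{\beta^\vee}$ with $\beta$ simple. Call it $(\eta^K,\eta)$. Then
\begin{equation}\label{eq:eta}
\eps\le\eta^K,\qquad\eta\le\eps^{c},\qquad\text{where }c=K^{-\operatorname{rank}G-1}.
\end{equation}
Let $\Sigma$ be the set of simple roots with $\ip{\nu}{\beta^\vee}\le\eta^K$, and let $\mu=\mu_\Sigma$. Define
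\[
F(z)=\prod_{w\notin W_\Sigma}\bigl(z-(w\chi)(\mu)\bigr)^{n_0},\qquad Q_b(z)=\prod_{v\in W_\Sigma}\bigl(z-(v\chi)(-b)\bigr)^{n_0},
\]
and
\[
\psi=F(\theta_\mu)u,\qquad\psi^*=\bar F(\theta_{\mu^*})u,
\]
where $\bar F$ has the complex conjugate coefficients. By \eqref{eq:dual}, $\psi^*$ is obtained from $\chi^*$ in the same way as $\psi$ is obtained from $\chi$.

Since $\chi$ lies in a fixed compact set, $\norm{\psi}\ll1$ and $\norm{\psi^*}\ll1$. By the choice of $n_0$ and the hypothesis on $u$,
\begin{equation}\label{eq:annihilate}
\norm{Q_b(\theta_{-b})\psi}\ll\eps\qquad(b\in Wa).
\end{equation}

Finally, put $L=\lceil\eta^{-2d-1}\rceil$ and $g=\max(0,1-|h-t|/L)$.

\subsection{The pairing recovers the mass}

\begin{lemma}\label{lem:pairing}
We have $\eta^{2d}\norm{gu}^2\ll|\ip{Jg\psi}{g\psi^*}|+L^{-1}+\eps$.
\end{lemma}

\begin{proof}
The commutator of $g$ with any fixed Hecke operator has norm $O(1/L)$. Let $f\in\C[\Lambda]$ be given by $f(\chi')=F(\chi'(\mu))^2$. By Lemma \ref{lem:cells}(c) and \eqref{eq:macdonald},
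\begin{align*}
\ip{Jg\psi}{g\psi^*}&=\ip{JF(\theta_\mu)gu}{\bar F(\theta_{\mu^*})gu}+O(L^{-1})\\
&=\ip{F(\theta_\mu)^2gu}{gu}+O(L^{-1})\\
&=\hat f(\chi)\norm{gu}^2+O(L^{-1}+\eps).
\end{align*}
In the last step we used that $\hat f$ has bounded degree and bounded coefficients.

It remains to show that $|\hat f(\chi)|\gg\eta^{2d}$. Keep $F$ fixed, and let $\chi'$ tend to $\chi$ along a generic line in \eqref{eq:macdonald}. A term with $w\notin W_\Sigma$ tends to zero, since $f(w\chi')$ vanishes to order at least $2n_0$, which exceeds the order of the pole. We sum the remaining terms using the identity $\hat1=1$ for the root system generated by $\Sigma$. This gives
\[
\hat f(\chi)=\frac{W_\Sigma(p^{-1})}{W(p^{-1})}\,F(\chi(\mu))^2\prod_{\beta>0,\ \ip{\beta}{\mu}>0}\frac{1-p^{-1}\chi(\beta^\vee)^{-1}}{1-\chi(\beta^\vee)^{-1}}.
\]
In the product $|\chi(\beta^\vee)|\ge p^\eta>1$, so each factor has modulus at least $1/4$.

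For $w\notin W_\Sigma$, the element $\mu-w^{-1}\mu$ is a non-negative integral combination of simple coroots. It involves a coroot outside $\Sigma$, since otherwise it would be orthogonal to $\mu$, forcing $w^{-1}\mu=\mu$. Hence $|(w\chi)(\mu)|\le p^{-\eta}|\chi(\mu)|$. It follows that $|F(\chi(\mu))|\gg\eta^d$, as required.
\end{proof}

\subsection{The lift is spread out on outward cells}

\begin{lemma}\label{lem:outward}
If $K$ is sufficiently large, then $\norm{\one_w\psi}_L\ll L^{-1}$ for every cell $w$ which is outward for $\nu$. The same holds for $\psi^*$ and $\nu^*$.
\end{lemma}

\begin{proof}
By symmetry it suffices to treat $\psi$. Fix a dominant $\lambda_0$ such that $\lambda_0-jb$ is dominant for all $b\in Wa$ and $0\le j\le d$. Put $\psi_k=\theta_{-k\lambda_0}\psi$ for $0\le k\le D$. These vectors have norm $O(1)$ and satisfy \eqref{eq:annihilate}.

Let $w$ be outward, and let $b$ and $S$ be as in Lemma \ref{lem:cells}(b). Parts (a) and (b) of that lemma give, for $0\le k<D$,
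\[
Q_b(S)\one_w\psi_k=\one_w\theta_{\lambda_0}Q_b(\theta_{-b})\psi_{k+1}+\sum_{w'>w}E_{w'}\one_{w'}\psi_{k+1},
\]
where the operators $E_{w'}$ have norm $O(1)$ and change heights by $O(1)$. The first term on the right has norm $O(\eps)$.

For $v\in W_\Sigma$ we have $v\nu=\nu+O(\eta^K)$. Since $\ip{\nu}{b}\le0$, every root of $Q_b$ has modulus at least $e^{-O(\eta^K)}$. So Lemma \ref{lem:poly} applies for every $n\le\eta^{-K}$, and gives
\[
\one_w\psi_k=A(S)\one_w\psi_k+A'(S)Q_b(S)\one_w\psi_k.
\]
For any $f$, the quantity $\norm{S^if}_R$ is at most the norm of $f$ on $\{|h-t+i\ell|\le R\}$. When $R\ge1$, each point lies in $O(R)$ of these sets. By Cauchy--Schwarz we conclude that
\begin{equation}\label{eq:recursion}
\norm{\one_w\psi_k}_R\ll\Bigl(\frac Rn\Bigr)^{1/2}+n^d\Bigl(\eps+\max_{w'>w}\norm{\one_{w'}\psi_{k+1}}_{R+Cn}\Bigr)
\end{equation}
for $R\ge1$ and $1\le n\le\eta^{-K}$, where $C$ is a constant.

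List the outward cells as $w_1,\dots,w_r$, in such a way that $w_i>w_j$ implies $i<j$. Every cell above an outward cell occurs in this list. Let $\tau=3d+6$, and put
\[
n_i=L^{\tau^{r+1-i}}\qquad(1\le i\le r+1).
\]
We choose $K$ so large that $n_1^{d+1}\le\eta^{-K}$ for all small $\eta$. Since $r\le D$, this is a condition on the root datum only. By \eqref{eq:eta} we then have $\eps\le n_1^{-d-1}$.

We claim that
\[
\norm{\one_{w_i}\psi_k}_{n_{i+1}^2}\ll n_i^{-1/3}\qquad(1\le i\le r,\ 0\le k\le r-i).
\]
We argue by induction on $i$, applying \eqref{eq:recursion} with $R=n_{i+1}^2$ and $n=n_i$. The first term is $n_i^{1/\tau-1/2}\le n_i^{-1/3}$, and $n_i^d\eps\le n_i^{-1}$. If $i=1$ there are no higher cells. Otherwise $R+Cn\le n_i^2$, so the induction hypothesis bounds the contribution of the higher cells by $O(n_i^dn_{i-1}^{-1/3})=O(n_i^{-2})$. This proves the claim.

Taking $k=0$, and using $n_{i+1}\ge L$ and $n_i\ge L^3$, we obtain the lemma.
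\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:quasimode}]
Expand
\[
\ip{Jg\psi}{g\psi^*}=\sum_{w,w'}\ip{J\one_{w'}g\psi}{\one_wg\psi^*}.
\]
By Corollary \ref{cor:opposite}, a term vanishes unless $w'$ is outward for $\nu$ or $w$ is outward for $\nu^*$. By Lemma \ref{lem:outward}, each remaining term is $O(1/L)$. Lemma \ref{lem:pairing} and \eqref{eq:eta} now give
\[
\norm{gu}^2\ll\eta^{-2d}(L^{-1}+\eps)\ll\eta\le\eps^c.
\]
Since $g\ge1/2$ on $\{|h-t|\le1\}$, the proposition follows.
\end{proof}

\end{document}
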